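\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Db}{\mathbb{D}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\Gb}{\mathbb{G}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Sc}{\mathcal{S}}
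\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\sq}{sq}
\DeclareMathOperator{\res}{res}

\begin{document}

\title[The average order of Tate--Shafarevich groups]{The average order of Tate--Shafarevich groups\\ of elliptic curves over $\Fb_q(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain an asymptotic formula, with a power saving, for the average of $\#\Sha(E)$ over all elliptic curves $E/\Fb_q(t)$ of height $B$, where curves of positive analytic rank contribute zero. The average is $\kappa_q q^{-1}B^{1/12}$ for an explicit Euler product $\kappa_q$. The field $\Fb_q$ is fixed and may have any characteristic, provided that $q$ exceeds an absolute constant. We also evaluate the first moment of $L(E,1)$ in this family, and the average of $\#\Sha(E)$ times the regulator in analytic rank one. The main step is a vanishing theorem, in a range linear in the degree of the discriminant, for the cohomology of the space of Weierstrass equations with coefficients in high exterior powers of the cohomology of the universal surface. It is proved by specializing to pullbacks of an elliptic modular surface with four singular fibers.
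\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $E$ be an elliptic curve over $K=\Fb_q(t)$. Its minimal discriminant is a divisor on $\Pb^1$ of degree $12n$ for some $n\ge 0$, and $\hgt(E)=q^{12n}$ is the \emph{height} of $E$. We write $\Ec_n$ for the finite set of isomorphism classes of this height. The Tate--Shafarevich group $\Sha(E)$ classifies the torsors under $E$ that have a point over every completion of $K$. It is finite when $L(E,1)\neq 0$. We put $\Sha_0(E)=\#\Sha(E)$ in that case, and $\Sha_0(E)=0$ otherwise.

\medskip

This paper determines the average of $\Sha_0(E)$ over $\Ec_n$ when $q$ is fixed and $n$ grows. By the Birch and Swinnerton-Dyer formula, this is a first moment of $L(E,1)$ weighted by reciprocals of Tamagawa numbers. A typical $L$--function in the family is a polynomial of degree about $12n$ in $q^{-s}$. We average its first $5n$ coefficients by elementary means. The difficulty lies in the later coefficients, the last of which carries the root number.

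\medskip

We treat these coefficients geometrically. Let $U_n$ be the variety of Weierstrass equations over $\Pb^1$ with discriminant of degree $12n$ and nonconstant $j$--invariant. Let $\Vc_{\Qb_\ell}$ be the sheaf on $U_n$ whose stalk is the part of $H^2$ of the Weierstrass surface on which the elliptic involution acts by $-1$ (see Proposition~\ref{prop:sheaf}). Up to sign, the $d$--th coefficient of the $L$--function is the trace of Frobenius on $\ext^d\Vc_{\Qb_\ell}$.

\begin{thm}[Vanishing for high exterior powers]\label{thm:vanish}
In every positive characteristic, if $d\ge 5n$ then
\[
H^i_c\bigl(U_n\otimes\overline{\Fb}_q,\ext^d\Vc_{\Qb_\ell}\bigr)=0\qquad\text{for } i>2\dim U_n-\lfloor n/200\rfloor .
\]
\end{thm}

To state the arithmetic consequences, let $v$ be a place of $K$, with completed local ring $\Oc_v$ and residue field of order $q_v$. Choose a Weierstrass equation over $\Oc_v$ according to Haar measure on its five coefficients, conditioned on being minimal. Let $N_v$ be the number of smooth rational points of its reduction and let $c_v$ be its Tamagawa number. Writing $\mathbf{E}$ for the expectation, we set
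\[
\alpha_q=\prod_v \mathbf{E}\Bigl[\frac{q_v}{N_v}\Bigr],\qquad
\kappa_q=\prod_v \mathbf{E}\Bigl[\frac{q_v}{c_vN_v}\Bigr].
\]
Both products converge absolutely and are $1+O(q^{-1/2})$. In the next three statements $q_0$, $n_0$ and $\eta>0$ are absolute constants, $q\ge q_0$ is any prime power, and $n\ge n_0$.

\begin{thm}[First moment of central values]\label{thm:moment}
We have
\[
\frac{1}{\#\Ec_n}\sum_{E\in\Ec_n}L(E,1)=\alpha_q+O(q^{-\eta n}).
\]
\end{thm}

If $E$ has analytic rank one, put $\Sha_1(E)=\#\Sha(E)\cdot R(E)$, where $R(E)$ is the regulator normalized as in \S\ref{sec:fib}. Put $\Sha_1(E)=0$ otherwise.

\begin{thm}[Average order of $\Sha$]\label{thm:sha}
We have
\begin{align*}
\frac{1}{\#\Ec_n}\sum_{E\in\Ec_n}\Sha_0(E)&=\kappa_q\,q^{n-1}\bigl(1+O(q^{-\eta n})\bigr),\\
\frac{1}{\#\Ec_n}\sum_{E\in\Ec_n}\Sha_1(E)&=\kappa_q\,q^{n-1}\bigl(6n+O(1)\bigr).
\end{align*}
\end{thm}

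Summing over $n$ counts the everywhere locally trivial torsors under curves of analytic rank zero.

\begin{cor}[Counting torsors by height]\label{cor:count}
For $B=q^{12n}$,
\[
\sum_{1<\hgt(E)\le B}\Sha_0(E)
=\frac{2\kappa_q\,q^{12}(1-q^{-9})(1-q^{-10})}{(q-1)(q^{11}-1)}\,B^{\frac{11}{12}}+O_q\bigl(B^{\frac{11-\eta}{12}}\bigr).
\]
\end{cor}

The exponent $1/12$ in Theorem~\ref{thm:sha} was expected. Over $\Qb$, Park, Poonen, Voight and Wood \cite[\S 6]{PPVW} derive an average of $B^{1/12+o(1)}$ from the Birch and Swinnerton-Dyer conjecture and a conjecture on the mean of $L(E,1)$, and they use it to calibrate their model for ranks. Related heuristics are due to Watkins \cite{Watkins} and, for quadratic twists, to Delaunay \cite{Delaunay}. Theorem~\ref{thm:moment} is the function field analogue of the first case of Young's moment conjecture for the family of all elliptic curves \cite[Conjecture 1.1]{Young}.

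\medskip

Over function fields, upper bounds for individual groups $\Sha(E)$ were given in \cite{GS,HP}, and Griffon and de Wit \cite{GdW} exhibited curves with $\#\Sha(E)=\hgt(E)^{1/12+o(1)}$. Selmer averages such as that of de Jong \cite{dJ} concern a fixed torsion subgroup of $\Sha$. The moments computed in \cite{BFKR} concern quadratic twists of one curve, and equidistribution theorems of the type in \cite{KS} concern the limit $q\to\infty$ with $n$ fixed. We know of no earlier asymptotic for the average order of $\Sha$ in the full family over a fixed global field. Our results leave out small $q$ and curves of analytic rank at least two, and in rank one they do not separate $\#\Sha$ from the regulator.

\medskip

The plan of combining a linear vanishing range with an exponential bound on Betti numbers follows Sawin \cite{Sawin} and Sawin and Shusterman \cite{SS}. It also underlies the work on moments of quadratic Dirichlet $L$--functions in \cite{BDPW,MPPRW} and on character sums in \cite{Ma}, where the vanishing comes from the homology of braid groups. Here it comes from a local Lefschetz theorem for perverse sheaves, applied along a family of surfaces whose conductor has degree only about $4n$. The other inputs are Tougeron's argument for finite determinacy \cite{Tougeron} and the classical fact that positive exterior powers of a reflection representation have no invariants.

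\section{Weierstrass fibrations over $\Pb^1$ and their $L$--functions}\label{sec:fib}

In this section we fix notation and recall the facts we need. General references are \cite{Silverman,Ulmer}. Let $p$ be the characteristic and let $k=\overline{\Fb}_q$. Fix a prime $\ell\ge 11$ different from $p$. The letter $C$ denotes an absolute constant whose value may change from line to line.

For $a=(a_1,a_2,a_3,a_4,a_6)$ put
\[
F=F_a=y^2+a_1xy+a_3y-x^3-a_2x^2-a_4x-a_6 .
\]
The discriminant $\Delta$ is a polynomial of total degree $7$ in the $a_i$ in every characteristic, and $j=c_4^3/\Delta$. Both are unchanged by the \emph{translations}
\[
(x,y)\mapsto(x+\rho_2,\;y+\rho_1x+\rho_3).
\]

\begin{lem}\label{lem:cubic}
\begin{enumerate}
\item In $\Zb[a,x,y]$ we have $\Delta\in(F,F_x,F_y)$.
\item A singular cubic is nodal if and only if $d\Delta\ne0$ there, and if and only if $c_4\neq 0$. Near a node, the universal cubic is \'etale locally $xy=\Delta$.
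\item Over a field with $Q$ elements there are $Q^2$ singular cubics with given $a_1,a_2$, and there are $Q^3$ cuspidal cubics in all.
\end{enumerate}
\end{lem}

\begin{proof}
The equations $F_y=F_x=F=0$ express $a_3,a_4,a_6$ as polynomials in $a_1,a_2,x,y$. They therefore define a reduced scheme, on which $\Delta$ vanishes. This gives (1) and the first count in (3). Now move the singular point to the origin, so that $a_3=a_4=a_6=0$. It is a node exactly when $a_1^2+4a_2\neq0$, which gives the second count. There $c_4=(a_1^2+4a_2)^2$, and
\[
\Delta\equiv-(a_1^2+4a_2)^3a_6 \pmod{(a_3,a_4,a_6)^2}.
\]
Finally, near a node the universal cubic is $xy=h$ for a function $h$ on the base. Its total space is smooth, so $h$ and $\Delta$ are both reduced equations of the nodal locus.
\end{proof}

\begin{defn}
For $n\ge1$ let $X=\bigoplus_{i\in\{1,2,3,4,6\}}H^0(\Pb^1,\Oc(in))$, an affine space of dimension $N=16n+5$. The group $\Gb_m$ acts by $z\cdot a=(z^ia_i)$. A point $a\in X$ defines a projective Weierstrass surface $S_a\to\Pb^1$ with generic fiber $E_a$. Let $U=U_n\subset X$ be the open set on which the binary forms $c_4(a)^3$ and $\Delta(a)$ are linearly independent. For an effective divisor $M$ on $\Pb^1$, let
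\[
\res_M:X\to J_M=\bigoplus_i H^0(M,\Oc(in)|_M)
\]
be the restriction map.
\end{defn}

Let $a\in X(\Fb_q)$. At a place $v$, let $q_v+1-t_v(a)$ be the number of rational points on the fiber of $S_a$. Let $\varepsilon_v(a)$ be $1$ if this fiber is smooth and $0$ otherwise. Set
\begin{gather*}
L_v(a,u)=\bigl(1-t_v(a)u^{\deg v}+\varepsilon_v(a)q_vu^{2\deg v}\bigr)^{-1},\\
L(a,u)=\prod_vL_v(a,u)=\sum_{A}\lambda_a(A)u^{\deg A}=\sum_{d\ge0}B_d(a)u^d,
\end{gather*}
where $A$ runs over effective divisors. Hasse's bound gives $|\lambda_a(A)|\le(2\sqrt q)^{\deg A}$.

Suppose that $\Delta(a)\ne0$ and that $E_a$ is not constant. Then $L(E_a,s)$ is a polynomial in $u=q^{-s}$. Its degree is four less than that of the conductor, and its inverse roots have absolute value $q$. The series $L(a,u)$ is obtained from it by deleting the Euler factors at the places where $a$ is not minimal. Since the conductor divides the minimal discriminant,
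\begin{equation}\label{eq:poly}
\begin{gathered}
L(a,u)\text{ is a polynomial of degree at most }12n\\
\text{whose inverse roots have absolute value at most }q .
\end{gathered}
\end{equation}

Let $R(E)$ be the determinant of the height pairing on $E(K)$ modulo torsion. We normalize the pairing by intersection numbers as in \cite{Shioda}, without a factor $\log q$. If $E\in\Ec_n$ has analytic rank $e\le1$, then $E(K)$ has rank $e$, the group $\Sha(E)$ is finite, and
\begin{equation}\label{eq:bsd}
\frac{L^{(e)}(E,1)}{(\log q)^e}=\frac{\#\Sha(E)\,R(E)\prod_vc_v}{q^{n-1}\,(\#E(K)_{\mathrm{tors}})^2}.
\end{equation}
For $e=0$ this is the theorem of Tate and Milne, for which see \cite{Tate,KT,Ulmer}. For $e=1$ one also needs \cite{Qiu}. In particular $L(a,1/q)\ge0$ for all $a\in U(\Fb_q)$.

Let $\pi:\Sc\to U$ be the universal surface. The elliptic involution splits $R\pi_*\Fb_\ell$ into an invariant and an anti-invariant part.

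\begin{prop}\label{prop:sheaf}
The invariant part has locally constant cohomology sheaves. The anti-invariant part is $\Vc[-2]$ for a $\Gb_m$--equivariant constructible sheaf $\Vc$ with stalks of dimension at most $12n$. The same construction over $\Zb_\ell$ gives a lift of $\Vc$ with free stalks. The resulting sheaf $\Vc_{\Qb_\ell}$ is mixed of weights at most $2$, and
\[
B_d(a)=(-1)^d\operatorname{Tr}\bigl(\mathrm{Frob}_a\mid\ext^d\Vc_{\Qb_\ell}\bigr)\qquad(a\in U(\Fb_q)).
\]
\end{prop}

\begin{proof}
Factor $\pi$ through $f:\Sc\to U\times\Pb^1$. The fibers of $f$ are irreducible, so $R^0f_*\Fb_\ell$ and $R^2f_*\Fb_\ell$ are geometrically constant and invariant. The sheaf $R^1f_*\Fb_\ell$ is anti-invariant. Up to a twist it is the $\ell$--torsion of the smooth locus of $f$, so its restriction to $\{a\}\times\Pb^1$ has no sections with finite support. The curve $X_1(\ell)$ has positive genus, so for $a\in U(k)$ the curve $E_a$ has no point of order $\ell$ over $k(t)$. Hence this restriction has $H^0=0$, and $H^2=0$ by the Weil pairing. Thus the anti-invariant part lies in degree $2$, and so does its $\Zb_\ell$--analogue, with free stalks. The other assertions follow from the trace formula, from \eqref{eq:poly}, and from \cite[3.3.1]{Deligne}.
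\end{proof}

\section{The sheaf $\Vc$ near surfaces of small conductor}\label{sec:local}

In this section we work over $k$ and ignore Tate twists. We single out a family of points of $U$ near which most of $\Vc$ is built from standard representations of symmetric groups. The family comes from two of the semistable fibrations with four singular fibers classified by Beauville \cite{Beauville}.

\begin{lem}\label{lem:family}
There is a tuple $\varphi=(\varphi_i)$ of forms $\varphi_i\in k[P,Q]$ of degree $i$ with the following properties.
\begin{enumerate}
\item $\Delta(\varphi)=\prod_{j=1}^4 l_j^{m_j}$, where the $l_j$ are pairwise independent linear forms and the $m_j\le5$ are prime to $p$.
\item The cubic $\varphi(P,Q)$ is smooth or nodal whenever $(P,Q)\ne(0,0)$.
\item The map $\Ab^2\times\Ab^3\to\Ab^5$ that applies a translation to $\varphi(P,Q)$ is \'etale over $\Delta\ne0$.
\end{enumerate}
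\end{lem}

\begin{proof}
For $p\neq3$ take $y^2+3Pxy+(P^3-Q^3)y=x^3$. Then
\[
\Delta=27Q^3(P^3-Q^3)^3,\qquad c_4=9P(P^3+8Q^3).
\]
For $p=3$ take $y^2+(P+Q)xy+P^2Qy=x^3+PQx^2$. Then
\[
\Delta=P^5Q^5(P^2-11PQ-Q^2),
\]
and the cubics with $PQ=0$ are visibly nodal. Lemma~\ref{lem:cubic}(2) now gives (1) and (2).

A nonsingular Weierstrass equation with a point of order $3$ has a unique translate $y^2+a_1xy+a_3y=x^3$ in which that point is the origin. For a point of order $5$ the same holds with the second family above, which is the Tate normal form. Marking a point of order prime to $p$ is an \'etale operation, and $(P,Q)\mapsto(3P,P^3-Q^3)$ is \'etale where $3Q\ne0$. This gives (3).
\end{proof}

Substituting binary forms for $P$ and $Q$ defines a morphism
\[
\varphi:Y=H^0(\Pb^1,\Oc(n))^2\longrightarrow X,\qquad\varphi(0)=0 .
\]
From now on $r=\lfloor n/200\rfloor$. We assume $r\ge1$, since otherwise Theorem~\ref{thm:vanish} is trivial.

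\begin{defn}
A pair $(P,Q)\in Y$ is \emph{good} if $\deg\gcd(P,Q)<r$ and each form $l_j(P,Q)$ is nonzero with more than $n-r$ distinct zeros.
\end{defn}

\begin{lem}\label{lem:good}
The pairs that are not good lie in a closed subset of $Y$ of codimension at least $r$. If $(P,Q)$ is good, then $\varphi(P,Q)\in U$, and $\prod_jl_j(P,Q)$ has at least $4n-12r$ simple zeros.
\end{lem}

\begin{proof}
Pairs with a common factor of degree $r$ depend on $r+2(n-r+1)$ parameters. Forms with at most $n-r$ distinct zeros depend on $n-r+1$ parameters. This gives the first claim. For a good pair $P/Q$ is nonconstant, and hence so is $j$. Let $\delta_j<r$ be $n$ minus the number of distinct zeros of $l_j(P,Q)$. Two of the four forms vanish together only where $P$ and $Q$ both vanish. So the multiple zeros of the product have total multiplicity at most $4\deg\gcd(P,Q)+2\sum_j\delta_j<12r$.
\end{proof}

For $m\le5$ prime to $p$, identify $\Ab^{m-1}$ with the space of polynomials $t^m+g_2t^{m-2}+\dots+g_m$. Let $\rho$ be the finite cover given by the choice of one root, and put $\Rc_m=\rho_*\Fb_\ell/\Fb_\ell$. We write $\Db$ for Verdier duality.

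\begin{lem}\label{lem:reflection}
For $e\ge1$, the stalk of $\Db(\ext^e\Rc_m)$ at the origin is zero.
\end{lem}

\begin{proof}
Let $\nu:\{t_1+\dots+t_m=0\}\to\Ab^{m-1}$ be the cover that orders the roots. For a representation $W$ of $S_m$ over $\Fb_\ell$, put $\underline W=(\nu_*\Fb_\ell\otimes W)^{S_m}$. Its stalks are the spaces $W^\Gamma$, where $\Gamma$ is the stabilizer of a point upstairs. Since $\nu$ is finite with smooth source and $\ell>m$, the dual of $\underline W$ is a shift of $\underline{W^\vee}$.

Take for $W$ the standard representation, so that $\Rc_m=\underline W$. Each $\Gamma$ is generated by transpositions. An element of $\ext^eW$ fixed by the transposition $(i\,j)$ is killed by contraction with the linear form $t_i-t_j$, and the forms belonging to transpositions in $\Gamma$ cut out $W^\Gamma$. Hence $(\ext^eW)^\Gamma=\ext^e(W^\Gamma)$. It follows that $\ext^e\Rc_m=\underline{\ext^eW}$, and that neither $\ext^eW$ nor its dual has nonzero $S_m$--invariants.
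\end{proof}

We use vanishing cycles over a general base in the following form. Let $T$ be strictly henselian with closed point $o$. Let $\pi:\Sc\to T$ be of finite type and smooth outside a closed subscheme that is quasi-finite over $T$. For a closed point $\xi$ of $\Sc_o$, let $\pi_\xi:\Sc_{(\xi)}\to T$ be the strict henselization, and let $\Phi_\xi$ be the cone of $\Fb_\ell\to R\pi_{\xi*}\Fb_\ell$. Then $\Phi_\xi$ is constructible, vanishes if $\pi$ is smooth at $\xi$, and commutes with arbitrary local base change. See \cite[Proposition 6.1]{Orgogozo} and \cite[Proposition 2.8]{Saito} (Proposition 1.8 in the arXiv version). If $\pi$ is proper, then proper base change gives a distinguished triangle on $T$,
\begin{equation}\label{eq:triangle}
R\Gamma(\Sc_o,\Fb_\ell)\longrightarrow R\pi_*\Fb_\ell\longrightarrow\bigoplus_\xi\Phi_\xi\longrightarrow ,
\end{equation}
whose first term is constant.

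We also use the local acyclicity of smooth morphisms \cite[XV]{SGA4}. If $\gamma:T\to T'$ is the map of strict henselizations induced by a smooth morphism, then $R\gamma_*\gamma^*\cong\mathrm{id}$. In particular $\gamma^*$ is fully faithful on bounded derived categories.

\begin{prop}\label{prop:product}
Let $(P,Q)$ be good, let $a^\circ=\varphi(P,Q)$, and let $M$ be an effective divisor of degree at most $r$. Then some \'etale neighborhood of $a^\circ$ in $U$ is also an \'etale neighborhood of a point $(x',0)$ in a product $X'\times\prod_b\Ab^{m_b-1}$, with $X'$ smooth, in such a way that:
\begin{enumerate}
\item the map $\res_M$ factors through $X'$;
\item there is an exact sequence $0\to\Vc'\to\Vc\to\bigoplus_b\Rc_{m_b}\to0$, in which $\Rc_{m_b}$ is pulled back from the factor indexed by $b$, and $\Vc'$ is pulled back from $X'$ and has stalks of dimension less than $5n$.
\end{enumerate}
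\end{prop}

\begin{proof}
All sheaves involved are constructible, so it suffices to work on the strict henselization $T$ of $X$ at $a^\circ$. Let $a$ be the universal equation over $T$, and let $\mf_T$ be the maximal ideal. Choose the coordinate $t$ so that $\infty$ lies neither in $M$ nor among the zeros of $\Delta(a^\circ)$. We regard divisors as monic polynomials in $t$.

Call $b\in k$ \emph{clean} if it is a simple zero of $\prod_jl_j(P,Q)$ and does not lie in $M$. If $l_j(P,Q)$ is the factor that vanishes there, the fiber over $b$ is nodal and $\Delta(a^\circ)$ vanishes to order $m_b:=m_j$. By Hensel's lemma,
\[
\Delta(a)=(\text{unit})\cdot D\cdot\prod_{b\text{ clean}}D_b
\]
with $D$ and $D_b$ monic in $\Oc_T[t]$ and $D_b\equiv(t-b)^{m_b}$ modulo $\mf_T$. Lemma~\ref{lem:good} gives $\deg D\le5(12r+r)=65r$. Hence
\begin{equation}\label{eq:degree}
\deg(D^2M)\le131r\le n .
\end{equation}
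Since $p\nmid m_b$, we can write $D_b(t)=g_b(t-\theta_b)$, where $g_b$ is monic with no term of degree $m_b-1$. The $g_b$ define a morphism $\beta=(\beta_b):T\to\prod_b\Ab^{m_b-1}$.

\smallskip
\noindent\textbf{Step 1: the product decomposition.}
Consider the scheme of pairs $(D,a)$ with $D$ monic of the above degree and dividing $\Delta(a)$. It is \'etale over $X$ at our point, because there $D$ is prime to $\Delta/D$. Divide with remainder, $a_i=a_i^{(0)}+D^2M\,a_i^{(1)}$. By \eqref{eq:degree} this identifies the scheme with $J\times\Ab$, where $J$ parameterizes the pairs $(D,a^{(0)})$ with $D\mid\Delta(a^{(0)})$, and $\Ab$ is the affine space of quotients $a^{(1)}$. So $J$ is smooth at our point, the projection $\gamma:T\to J$ is a submersion, and $\res_M$ factors through $\gamma$. Put $\Tc=\bigoplus_i\Oc(in)$, and let $Z$ be the divisor of $D^2M$ at the closed point. Then $\ker d\gamma=H^0(\Tc(-Z))$.

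We claim that $d\beta$ is surjective on $\ker d\gamma$. Near $t=b$ write $\Delta(a)=w\cdot g_b(t-\theta_b)$ with $w$ a unit. A first order variation at $a^\circ$ satisfies
\[
\dot\Delta\equiv w\cdot\dot g_b(t-b)\pmod{(t-b)^{m_b-1}},
\]
and $\deg\dot g_b\le m_b-2$. So $d\beta$ is, up to an isomorphism of its target, the map on global sections induced by the $\Oc_{\Pb^1}$--linear map
\[
d\Delta:\Tc\longrightarrow\bigoplus_{b\text{ clean}}\Oc/(t-b)^{m_b-1}.
\]
This map of sheaves is surjective by Lemma~\ref{lem:cubic}(2). Let $\Nc$ be its kernel. Variations of $(P,Q)$ lie in $\Nc$ by Lemma~\ref{lem:family}(1), and so do infinitesimal translations. Together they give a map
\[
\Oc(n)^{2}\oplus\Oc(n)\oplus\Oc(2n)\oplus\Oc(3n)\longrightarrow\Nc
\]
of bundles of rank $5$. It is generically an isomorphism by Lemma~\ref{lem:family}(3). Since $\deg Z\le n$, we get $H^1(\Nc(-Z))=0$. As $Z$ contains no clean point, the claim follows.

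Thus $(\gamma,\beta)$ is a submersion. After adding coordinates, $T$ becomes the strict henselization of $X'\times\prod_b\Ab^{m_b-1}$, where $X'$ is the product of an affine space and a smooth open subset of $J$. This proves (1).

\smallskip
For each zero $b$ of $\Delta(a^\circ)$, write $\Phi_b=\Phi_\xi$, where $\xi$ is the singular point of the fiber over $b$. These $\xi$ include all singular points of $S_{a^\circ}$.

\smallskip
\noindent\textbf{Step 2: if $b$ is clean, then $\Phi_b\cong\beta_b^*\Rc_{m_b}[-2]$.}
Let $\Sigma$ be the strict henselization of $T\times\Ab^1$ at $(a^\circ,b)$. By Lemma~\ref{lem:cubic}(2), $\Sc_{(\xi)}$ is the henselized node $xy=D_b$ over $\Sigma$. By base change from the universal node, the direct image of $\Fb_\ell$ on $\Sigma$ has two cohomology sheaves: $\Fb_\ell$ in degree $0$, and the extension by zero of $\Fb_\ell$ from $\{D_b\ne0\}$ in degree $1$. Push these forward to $T$. By local acyclicity the first gives $\Fb_\ell$. The second gives $(\rho_{b*}\Fb_\ell/\Fb_\ell)[-1]$, where $\rho_b:\{D_b=0\}\to T$ is the finite projection. This proves the assertion.

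\smallskip
\noindent\textbf{Step 3: if $b$ is not clean, then $\Phi_b$ is pulled back along $\gamma$.}
Let $a'$ be the equation obtained from $a$ by freezing $a^{(1)}$ at its value at the closed point. It is pulled back from $J$. Let $(\Oc,\mf)$ be the henselian local ring of $T\times\Ab^3_{t,x,y}$ at $\xi$, and put $F=F_a$ and $F'=F_{a'}$. By base change for vanishing cycles, it suffices to show that $\Oc/(F)\cong\Oc/(F')$ over $\Oc_T$.

We have $F=F'+D^2G$ with $G\in\mf$. Also $D\in\mf$ and $\Delta(a')\equiv\Delta(a)$ modulo $D^2$, so $\Delta(a')$ is a unit times $D$ in $\Oc$. By Lemma~\ref{lem:cubic}(1),
\[
D\equiv\delta\pmod{F'},\qquad \delta=h_1F'_x+h_2F'_y\in\mf
\]
for some $h_1,h_2\in\Oc$. Hence $F$ is a unit times $F'+\delta^2G'$ for some $G'\in\mf$. Taylor expansion gives
\[
F'(x+h_1\delta\theta,\;y+h_2\delta\theta)=F'+\delta^2\bigl(\theta+\theta^2H(\theta)\bigr)
\]
for a polynomial $H\in\Oc[\theta]$. By Hensel's lemma there is $\theta\in\mf$ with $\theta+\theta^2H(\theta)=G'$. For this $\theta$, the substitution above is an $\Oc_T[t]$--algebra endomorphism of $\Oc$ that induces the identity on $\mf/\mf^2$. It is therefore an automorphism, and it carries $(F')$ to $(F)$.

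\smallskip
\noindent\textbf{Step 4: the exact sequence.}
By Proposition~\ref{prop:sheaf}, the triangle \eqref{eq:triangle} reduces to $\Vc_{a^\circ}\to\Vc\to\bigoplus_b\Phi_b[2]$, whose first term is a constant sheaf. By Step 2 we obtain a surjection $\Vc\to\bigoplus_{b\text{ clean}}\beta_b^*\Rc_{m_b}$. Its kernel $\Vc'$ fits into a triangle
\[
\Vc_{a^\circ}\longrightarrow\Vc'\longrightarrow\bigoplus_{b\text{ not clean}}\Phi_b[2]\longrightarrow .
\]
The outer terms are pulled back from the strict henselization of $X'$. By full faithfulness, so is $\Vc'$.

We may therefore compute the dimensions of the stalks of $\Vc'$ at points where every $g_b$ is separable. There are at most $4n$ clean points, so
\[
\sum_{b\text{ clean}}(m_b-1)\ge(12n-\deg D)-4n .
\]
The stalks of $\Vc$ have dimension at most $12n$. Hence those of $\Vc'$ have dimension at most $4n+\deg D<5n$.
\end{proof}

\section{Cohomology and trace sums of $\ext^d\Vc$}\label{sec:count}

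In this section we pass from the local description to global cohomology, and then to sums over $\Fb_q$. The link is the following form of the local Lefschetz theorem. We use the middle perverse $t$--structure of \cite{BBD}.

\begin{lem}\label{lem:depth}
Let $\varphi:Y\to X$ be a morphism of smooth irreducible $k$--varieties, and let $\Fc\in{}^pD^{\ge\dim X}(X,\Fb_\ell)$. Suppose that $\varphi^*\Fc$ vanishes outside a closed subset of codimension at least $r$ in $Y$. Then $\Hc^i(\varphi^*\Fc)=0$ for all $i<r$.
\end{lem}

\begin{proof}
The pullback of $\Fc$ to $Y\times X$ lies in ${}^pD^{\ge\dim X+\dim Y}$. The graph of $\varphi$ is locally cut out by $\dim X$ equations, and restriction to the zero set of one function lowers perverse degrees by at most one \cite[4.1.10]{BBD}. So $\varphi^*\Fc\in{}^pD^{\ge\dim Y}$.

Let $i$ be minimal with $\Hc^i(\varphi^*\Fc)\ne0$. Let $\iota:W\to Y$ be a sufficiently small dense open subset of a component of the closure of its support. Then $\Hc^i(\iota^!\varphi^*\Fc)=\iota^*\Hc^i(\varphi^*\Fc)\neq0$. The cosupport condition now gives $i\ge\dim Y-\dim W\ge r$.
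\end{proof}

\subsection{Proof of Theorem~\ref{thm:vanish}}

We prove a stronger statement that allows congruence conditions.

\begin{prop}\label{prop:vanish}
Let $\deg M\le r$, and let $\Kc$ be a $\Gb_m$--equivariant constructible $\Fb_\ell$--sheaf on $J_{M,k}$. If $d\ge5n$, then
\[
H^i_c\bigl(U_k,\ext^d\Vc\otimes\res_M^*\Kc\bigr)=0\qquad\text{for }i>2N-r .
\]
\end{prop}

\begin{proof}
Let $\Gc$ be the extension by zero of this sheaf to $X_k$, and put $\Fc=(\Db\Gc)[-2N]$. Since $\Gc$ is a sheaf, $\Fc\in{}^pD^{\ge N}$.

Let $(P,Q)$ be good. By Proposition~\ref{prop:product}, near $\varphi(P,Q)$ the sheaf $\Gc$ has a finite filtration whose graded pieces are the external products
\[
\bigl(\ext^{d_0}\Vc'\otimes\res_M^*\Kc\bigr)\boxtimes\Bigl(\mathop{\boxtimes}_b\ext^{d_b}\Rc_{m_b}\Bigr),\qquad d_0+\sum_bd_b=d .
\]
A nonzero piece has $d_0<5n$, so some $d_b$ is positive. Duality commutes with external products. By Lemma~\ref{lem:reflection}, the dual of every piece therefore has zero stalk at $\varphi(P,Q)$, and the same follows for $\Fc$.

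Lemmas~\ref{lem:good} and \ref{lem:depth} now show that $\Hc^i(\Fc)_0=0$ for $i<r$, since $\varphi(0)=0$. The complex $\Fc$ is equivariant for an action of $\Gb_m$ that contracts $X$ to the origin, so $H^i(X_k,\Fc)=\Hc^i(\Fc)_0$ by the contraction lemma \cite[Lemma 6]{Braden}. Finally, $H^i(X_k,\Fc)$ is dual to $H^{2N-i}_c(X_k,\Gc)$.
\end{proof}

The sheaf $\ext^d\Vc$ is the reduction of a $\Zb_\ell$--sheaf with free stalks. By Nakayama's lemma, vanishing above a given degree passes from $\Fb_\ell$ to $\Qb_\ell$. Taking $M=0$ proves Theorem~\ref{thm:vanish}.

\subsection{Betti numbers}

For $\omega\in J_M$ put
\[
U_\omega=\{(z,a)\in\Gb_m\times U:\res_M(a)=z\cdot\omega\}.
\]
We use the following case of \cite[Theorem 12]{Katz}. A closed subscheme of $\Ab^{h}_k$ defined by $h'$ equations of degree at most $e$ has compactly supported Betti numbers whose sum is at most $3(2+e)^{h+h'}$.

\begin{lem}\label{lem:betti}
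If $\deg M\le r$, then $\sum_i\dim H^i_c(U_{\omega,k},\ext^d\Vc_{\Qb_\ell})\le C^n$ for all $d$.
\end{lem}

\begin{proof}
We may assume $d\le12n$. Let $\Cc\to U_\omega$ be the product of $\Gb_m$ with the complement of the zero section in the universal surface. It carries the elliptic involution and the inversion of $\Gb_m$. The part of its compactly supported direct image on which both act by $-1$ is $\Vc_{\Qb_\ell}[-3]$. The shift is odd, so the K\"unneth formula embeds $H^{*}_c(U_{\omega,k},\ext^d\Vc_{\Qb_\ell})$ in $H^{*+3d}_c(\Cc^d,\Qb_\ell)^{S_d}$, where $\Cc^d$ is the fiber power over $U_{\omega,k}$.

Stratify $\Cc^d$ by the type of the image divisor on $\Pb^1$. The type records the multiplicity $e_\infty$ at $\infty$ and the number $e_i$ of finite points of each multiplicity $i$. There are at most $2^d$ strata. Each is a disjoint union of pieces, indexed by the pattern of coincidences among the $d$ points, which $S_d$ permutes transitively. The invariant cohomology of the stratum is thus contained in the invariants of one piece under $\prod_iS_{e_i}$. This group acts freely, and the quotient $W$ parameterizes:
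\begin{itemize}
\item a point $(z,a)\in U_\omega$, and $e_\infty$ points of $\Cc$ above it over $t=\infty$;
\item monic polynomials $f_i$ of degree $e_i$ with squarefree product;
\item for each $i$, a list of $i$ solutions $(x,y,w,w')$ modulo $f_i$ of the equations $F_a(x,y)=0$ and $ww'=1$.
\end{itemize}
It suffices to bound the Betti numbers of $W$ by $C^n$.

Introduce as further variables the coefficients of the products $h_i=\prod_{j\ge i}f_j$, which satisfy $h_i=f_ih_{i+1}$ and $\sum_i\deg h_i\le d$. Squarefreeness is expressed by $g_1h_1+g_2\,dh_1/dt=1$, with $g_1,g_2$ uniquely determined by $\deg g_1,\deg g_2<\deg h_1$. (Omit this condition if $h_1=1$.) Reduce $a$ successively modulo $h_1,h_2,\dots$, and reduce the $i$--th remainder modulo $f_i$, taking all quotients and remainders as variables. Each solution modulo $f_i$ then needs only $O(e_i)$ variables and equations, including the quotients that witness the two congruences. The condition $z\ne0$ needs one more variable.

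So if $U$ is replaced by $X$, then $W$ is defined by $O(n)$ equations of bounded degree in $O(n)$ variables. The same holds if $U$ is replaced by $X\setminus U$. Indeed that set is defined by $2\times2$ minors of bounded degree, and $N+1$ general linear combinations of them define the same set. Katz's bound and excision finish the proof.
\end{proof}

\begin{cor}\label{cor:large}
Let $M$ be defined over $\Fb_q$ with $\deg M\le r$, and let $\omega\in J_M(\Fb_q)$. For $d\ge5n$,
\[
\Bigl|\sum_{\substack{a\in U(\Fb_q)\\ \res_M(a)=\omega}}B_d(a)\Bigr|\le C^nq^{N+d-r/2}.
\]
\end{cor}

\begin{proof}
Let $o:\Gb_m\to J_M$ be the orbit map of $\omega$. Apply Proposition~\ref{prop:vanish} to the sheaves $R^jo_!\Fb_\ell$, which vanish for $j>2$. The Leray spectral sequence shows that $H^i_c(U_{\omega,k},\ext^d\Vc)=0$ for $i>2N-r+2$, and the same follows over $\Qb_\ell$. In degree $i$ the weights are at most $2d+i$ by \cite[3.3.1]{Deligne}. The trace formula and Lemma~\ref{lem:betti} therefore bound the sum of $B_d$ over $U_\omega(\Fb_q)$ by $C^nq^{N+d-r/2+1}$. This sum is $q-1$ times the one in the statement, because $B_d(z\cdot a)=B_d(a)$.
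\end{proof}

\section{Averaging over elliptic curves by height}\label{sec:average}

In this section we evaluate the remaining coefficients, sieve for minimality and Tamagawa numbers, and prove the main theorems. Throughout, $q$ and $n$ are larger than suitable absolute constants, and $u$ is a complex number with $|u|\le2/q$. Integrals are over $\Oc_v^5$, or over the product of these spaces, with Haar probability measure. A quantity is \emph{negligible} if its absolute value is at most $C^nq^{N-\eta' n}$ for an absolute constant $\eta'>0$. For $q\ge C^{2/\eta'}$ such a quantity is $O(q^{N-\eta' n/2})$.

When $\Delta(a)\ne0$, put $\sq(a)=\sum_{v(\Delta)\ge2}v(\Delta)\deg v$. By Lemma~\ref{lem:cubic}(2), a simple zero of $\Delta$ is a pole of $j$. So every $a\notin U$ has $\Delta(a)=0$ or $\sq(a)=12n$.

\begin{lem}\label{lem:tail}
\begin{enumerate}
\item For $e\ge2$, the set $\{a\in\Oc_v^5:v(\Delta)\ge e\}$ has measure at most $7q_v^{-\max(2,e/7)}$.
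\item For $1\le\delta\le n/2$, at most $C^nq^{N-\delta/21}$ points $a\in X(\Fb_q)$ have $\Delta(a)=0$ or $\sq(a)>\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Parts (2) and (3) of Lemma~\ref{lem:cubic} give the bound $2q_v^{-2}$. After a linear change of the five variables, $\Delta$ is a constant times a monic polynomial of degree $7$ in one of them. If $v(\Delta)\ge e$, that variable is within $q_v^{-e/7}$ of one of the seven roots. This gives the bound $7q_v^{-e/7}$.

(2) For such $a$, over $k$ we can write $\Delta(a)=G^2H$, where $G$ is a nonzero form of degree $g=\lceil\delta/3\rceil$. By (1) and the Lang--Weil estimate, vanishing of $\Delta$ to order $e\ge2$ at a given point has codimension at least $\max(2,e/7)$ in the space of jets. Since $2g\le n$, the jets at the zeros of $G$ are independent. Let these zeros have multiplicities $g_i$ and allow them to move. The resulting locus in $X$ has codimension at least
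\[
\sum_i\bigl(\max(2,2g_i/7)-1\bigr)\ge g/7 .
\]
Normalizing one coefficient of $G$, we cover the locus by linear projections of $g+1$ affine varieties, each defined by $12n+1$ equations of degree at most $7$. By B\'ezout's inequality its closure has total degree at most $C^n$. An affine variety of total degree $e$ and dimension $h$ has at most $eq^h$ points over $\Fb_q$.
\end{proof}

\begin{prop}\label{prop:congruence}
Let $M$ be an effective divisor over $\Fb_q$ of degree at most $r$. Let $g=\prod_vg_v$, where $g_v:\Oc_v^5\to[-1,1]$ depends only on $a$ modulo $M$, and $g_v=1$ for $v$ outside $M$. Then
\[
\sum_{a\in U(\Fb_q)}g(a)L(a,u)=q^N\prod_v\int g_vL_v(\cdot,u)+O\bigl(C^nq^{N+5\deg M-r/2}\bigr).
\]
Moreover $\int L_v(\cdot,u)=1+O\bigl((\sqrt q\,|u|)^{3\deg v}\bigr)$.
\end{prop}

\begin{proof}
The coefficients with $5n\le d\le12n$ contribute to the error term, by Corollary~\ref{cor:large} applied to each of the $q^{5\deg M}$ classes $\omega$.

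For $d<5n$ we may extend the sum from $U$ to $X$. Indeed, if $\Delta(a)=0$ then $|\lambda_a(A)|\le1$, and if $E_a$ is a nonconstant elliptic curve then \eqref{eq:poly} applies. In both cases $|B_d(a)u^d|\le C^n$, and Lemma~\ref{lem:tail} shows that at most $C^nq^{N-n/42}$ points lie outside $U$. If $E_a$ is constant, then $a$ arises from a constant equation by scaling with a form of degree $n$ and translating by forms of degrees $n$, $2n$, $3n$ \cite[VII.1.3]{Silverman}. There are at most $q^{7n+9}$ such $a$, and each has $|B_d(a)u^d|\le C^nq^{5n/2}$.

Next we record two local averages. Each point $(x,y)$ over the residue field lies on the cubic for exactly one value of $a_6$. So $\lambda_a(v)=t_v(a)$ has mean zero over $a_6$ modulo $v$. Now fix $a_1,a_2$ and let $(a_3,a_4,a_6)$ be uniform modulo $v$. The $q_v^2$ events that a given affine point lies on the cubic are pairwise independent of probability $1/q_v$, so $t_v^2$ has mean $q_v-1$. By Lemma~\ref{lem:cubic}(3), $\varepsilon_vq_v$ has the same mean. Hence $\lambda_a(2v)=t_v^2-\varepsilon_vq_v$ has mean zero. This already gives the last assertion of the proposition.

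Call $A$ \emph{relevant} if every place of $A$ outside $M$ has multiplicity at least $3$. We have shown that $\int g\,\lambda(A)=0$ unless $A$ is relevant. The same holds for $\sum_{a\in X(\Fb_q)}g(a)\lambda_a(A)$ when $\deg A<5n$. To see this, let $M'$ be the sum of $M$ and the places of $A$ outside $M$. The summand depends only on $a$ modulo $M'$. Since $\deg M'\le6n$, the coefficient $a_6$ is uniform modulo $M'$, so a place of multiplicity one outside $M$ makes the sum vanish. If there is no such place, then $\deg M'\le r+5n/2\le3n$. In that case $a_3,a_4,a_6$ are all uniform modulo $M'$, so a place of multiplicity two outside $M$ makes the sum vanish.

If $\deg A\le n/2$, then $\deg M'\le n$, and the sum over $X(\Fb_q)$ equals $q^N\int g\,\lambda(A)$ exactly. A relevant divisor has the form $A_0+3A_3+4A_4+5A_5$ with $A_0$ supported on $M$, so at most $C^{n+d}q^{d/3}$ of them have degree $d$. By Hasse's bound, the terms with $\deg A>n/2$ therefore contribute at most
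\[
q^N\sum_{d>n/2}C^{n+d}q^{-d/6}\le C^nq^{N-n/12}
\]
to the sum, and also to the expansion of the main term.
\end{proof}

\begin{defn}
A \emph{weight} is a family of functions $w_v:\Oc_v^5\to[0,1]$ with two properties. First, $w_v=1$ where $v(\Delta)\le1$. Second, on the set where $v(\Delta)=e\ge2$, the function $w_v$ depends only on $a$ modulo $\mf_v^{3e}$, where $\mf_v$ is the maximal ideal. We write $w=\prod_vw_v$.
\end{defn}

\begin{lem}\label{lem:weights}
Let $w^{\min}_v$ be the indicator function of minimal equations, and let $w^{\mathrm{Tam}}_v=w^{\min}_v/c_v$. Both families are weights.
\end{lem}

\begin{proof}
An equation with $v(\Delta)\le1$ is minimal and has $c_v=1$. An equation is nonminimal exactly when an integral translate of it has $a_i\in\mf_v^i$ for all $i$, which is a condition modulo $\mf_v^6$.

Let $a$ be minimal with $v(\Delta)=e$. The volume of $E_a(K_v)$ for the invariant differential is $c_vN_v/q_v$. The nonintegral points have volume $1/q_v$. The integral points have volume $\lim_j q_v^{-j}\nu_j$, where $\nu_j$ counts the solutions of $F_a\equiv0$ modulo $\mf_v^j$. By Lemma~\ref{lem:cubic}(1), every solution modulo $\mf_v^{e+1}$ has $\min(v(F_x),v(F_y))\le e$. Hensel's lemma then shows that $q_v^{-j}\nu_j$ is constant for $j\ge2e+1$. So $c_v$ depends only on $a$ modulo $\mf_v^{2e+1}$.
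\end{proof}

\begin{thm}[Weighted first moment]\label{thm:weighted}
For every weight $w$, uniformly for $|u|\le2/q$, the difference
\[
\sum_{a\in U(\Fb_q)}w(a)L(a,u)-q^N\sigma(w,u),\qquad\text{where }\ \sigma(w,u)=\prod_v\int w_vL_v(\cdot,u),
\]
is negligible. The product converges absolutely, is bounded by an absolute constant, and satisfies $\sigma(w,1/q)=1+O(q^{-1/2})$.
\end{thm}

\begin{proof}
For a divisor $D=\sum e_vv$ all of whose nonzero multiplicities are at least $2$, put
\[
g_D=\prod_{v\in D}(w_v-1)\,\mathbf 1_{v(\Delta)=e_v}.
\]
This is a function of $a$ modulo $3D$, and $w=\sum_Dg_D$ on $U(\Fb_q)$. For a given $a$, at most $2^{6n}$ terms are nonzero, and they all have $\deg D\le\sq(a)$.

Put $\delta=n/20000$. By \eqref{eq:poly} we have $|L(a,u)|\le3^{12n}$, so Lemma~\ref{lem:tail}(2) shows that the terms with $\deg D>\delta$ contribute negligibly. Apply Proposition~\ref{prop:congruence} with $M=3D$ to each of the at most $4q^\delta$ remaining divisors. The errors add up to at most $C^nq^{N+16\delta-r/2}$, which is negligible.

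We have $\max(2,e/7)\ge\frac32+\frac e{28}$, and the local factors $L_v$ are uniformly bounded. By Lemma~\ref{lem:tail}(1), the main term attached to any $D$ is therefore at most
\[
Cq^N\prod_{v\in D}Cq_v^{-3/2-e_v/28}
\]
in absolute value. These bounds have sum $O(q^N)$ even after each is multiplied by $q^{\deg D/56}$. So restoring the main terms with $\deg D>\delta$ costs $O(q^{N-\delta/56})$, and the completed sum is $q^N\sigma(w,u)$. Finally, each factor of $\sigma(w,1/q)$ is $1+O(q_v^{-3/2})$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:moment} and \ref{thm:sha}]
Let $G$ be the group generated by scalings in $\Fb_q^\times$ and translations by forms of degrees $n$, $2n$, $3n$. It has order $(q-1)q^{6n+3}$. The everywhere minimal equations in $X(\Fb_q)$ for a curve $E\in\Ec_n$ form one $G$--orbit, with stabilizer $\operatorname{Aut}_K(E)$. This stabilizer has order $2$ if $j(E)$ is nonconstant, and order at most $24$ in general.

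Call $E\in\Ec_n$ \emph{exceptional} if $j(E)$ is constant or $E(K)$ has a nonzero torsion point $P$. In the second case the height formula \cite[Theorem 8.6]{Shioda} gives
\[
0=2n+2(P\cdot O)-\sum_{b\in\Pb^1(k)}\operatorname{contr}_b(P).
\]
The local term vanishes when $P$ meets the identity component, and by the table there it is always at most $\operatorname{ord}_b(\Delta)/4$. It follows that every exceptional curve has $\sq\ge8n$, so the minimal equations of exceptional curves are negligible in number. It also follows that the torsion subgroup embeds in the product of the component groups, so its order is at most $2^{12n}$. By \eqref{eq:poly} and \eqref{eq:bsd}, each of $L(E,1)$, $q^{1-n}\Sha_0(E)$ and $q^{1-n}\Sha_1(E)$ is then at most $C^n$. We may therefore add or remove exceptional curves freely.

Apply Theorem~\ref{thm:weighted} at $u=0$ and at $u=1/q$, and use \eqref{eq:bsd}. Up to factors $1+O(q^{-\eta n})$, we obtain
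\begin{align*}
\#\Ec_n&=\frac{2q^N}{\#G}\,\sigma(w^{\min},0),\\
\sum_{E\in\Ec_n}L(E,1)&=\frac{2q^N}{\#G}\,\sigma(w^{\min},1/q),\\
\sum_{E\in\Ec_n}\Sha_0(E)&=\frac{2q^N}{\#G}\,q^{n-1}\,\sigma(w^{\mathrm{Tam}},1/q).
\end{align*}
Since $L_v(a,1/q)=q_v/N_v$, division gives Theorem~\ref{thm:moment} and the first formula of Theorem~\ref{thm:sha}.

For the second formula, let $a\in U(\Fb_q)$ be everywhere minimal, and let $h(a)$ be the degree of $L(a,u)$. The conductor exponent is at most $v(\Delta)$, with equality if $v(\Delta)\le1$. Hence $0\le12n-4-h(a)\le\sq(a)$. Put
\[
L^\sharp(a)=\Bigl(\frac{h(a)}2\,L(a,u)-u\frac{\partial L}{\partial u}(a,u)\Bigr)\Big|_{u=1/q}.
\]
By the functional equation, $L^\sharp(a)=0$ if the root number is $+1$, and $L^\sharp(a)=L'(E_a,1)/\log q$ if it is $-1$. So $\Sha_1(E_a)=q^{n-1}w^{\mathrm{Tam}}(a)L^\sharp(a)$ whenever $E_a$ is not exceptional. Theorem~\ref{thm:weighted} and Cauchy's estimate show that the derivative terms contribute $O(q^N)$ to the weighted sum. Since $L(a,1/q)\ge0$, we get
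\begin{multline*}
\sum_{a\in U(\Fb_q)}w^{\mathrm{Tam}}(a)L^\sharp(a)=6n\,q^N\sigma(w^{\mathrm{Tam}},1/q)\\
+O\Bigl(q^N+\sum_{a\in U(\Fb_q)}\sq(a)L(a,1/q)\Bigr).
\end{multline*}
Write $\sq=\sum_v\sum_{e\ge2}e\deg v\cdot\mathbf 1_{v(\Delta)=e}$. The terms with $e\deg v>n/20000$ contribute negligibly by Lemma~\ref{lem:tail}(2). By Proposition~\ref{prop:congruence} and Lemma~\ref{lem:tail}(1), the others contribute a negligible quantity plus
\[
O\Bigl(q^N\sum_v\sum_{e\ge2}e\deg v\cdot q_v^{-3/2-e/28}\Bigr)=O(q^N).
\]
This proves the second formula.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
Up to a null set, the nonminimal equations over $\Oc_v$ form a disjoint union of $q_v^6$ translates of $\prod_i\mf_v^i$. They therefore have measure $q_v^{-10}$, as in \cite{CS}. Thus $\sigma(w^{\min},0)=(1-q^{-9})(1-q^{-10})$, and the formulas above give
\[
\sum_{E\in\Ec_n}\Sha_0(E)=\frac{2\kappa_q(1-q^{-9})(1-q^{-10})}{q-1}\,q^{11n+1}\bigl(1+O(q^{-\eta n})\bigr).
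\]
Now sum the geometric series. The heights with $n<n_0$ contribute $O_q(1)$.
\end{proof}

\begin{rmk}
The indicator function of equations with smooth or nodal reduction is a weight, and products of weights are weights. So Theorems~\ref{thm:moment} and \ref{thm:sha} also hold for semistable curves, with the expectations in $\alpha_q$ and $\kappa_q$ conditioned on semistability.
\end{rmk}

Over $\Qb$, the conjectures in \cite{Young,Watkins,PPVW} suggest in the same way that the average of $\Sha_0(E)$ over curves of naive height at most $B$ is asymptotic to a constant times $B^{1/12}$. Our argument gives no information about that statement, since we have no substitute for Corollary~\ref{cor:large} over the integers.

\end{document}
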